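\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\N}{\nabla}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gd}{\delta}
\newcommand{\gl}{\lambda}
\newcommand{\gw}{\omega}
\newcommand{\gz}{\zeta}
\newcommand{\gU}{\Upsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\IP}[1]{\left\langle #1 \right\rangle}

\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
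\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[Convergence of pluriclosed flow on Hopf surfaces]{Convergence of pluriclosed flow to solitons on Hopf surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the pluriclosed flow on any Hopf surface, with arbitrary initial data, exists for all time and converges to a steady soliton. This proves a conjecture of Streets. On primary surfaces of class $1$ the convergence is exponential modulo a one-parameter group of automorphisms. On those of class $0$ the complex structure jumps in the limit, and we determine the rate of the jump.
\end{abstract}


\maketitle

\section{Introduction}

Pluriclosed flow, introduced by Streets and Tian \cite{ST10}, extends K\"ahler-Ricci flow to Hermitian metrics with $\del\delb\gw=0$. Up to diffeomorphisms it is the gradient flow of a Perelman-type eigenvalue \cite{OSW,ST13}. The critical points are the steady solitons, which satisfy
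\begin{align}\label{f:soliton}
\Rc-\tfrac14H^2+\N^2f=0,\qquad d^*H+i_{\N f}H=0,\qquad H=d^c\gw.
\end{align}
Streets (\cite{St19} Theorem 1.1) proved that a compact complex surface with a steady soliton is either K\"ahler and Calabi-Yau or a Hopf surface, and he constructed solitons on Hopf surfaces of class $1$. Zhang and Zhou \cite{ZZ} recently finished the classification, showing that these solitons are unique up to scaling and automorphisms and that surfaces of class $0$ carry none.

The reason given in \cite{St19} for expecting these solitons is dynamical: every solution of the flow on a Hopf surface should be nonsingular and should converge to one, possibly with a jump of the complex structure. This was made precise in (\cite{St20} Conjecture 7.6). The purpose of this paper is to prove that conjecture.

To state the result, let $W=\mathbb C^2\setminus\{0\}$. By Kodaira \cite{Kod2}, every Hopf surface is a free finite quotient of a \emph{primary} one $M_\gl=W/\IP{\gamma_\gl}$, where
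\begin{align}\label{f:gamma}
\gamma_\gl(z_1,z_2)=\big(\ga(z_1+\gl z_2^m),\,\gb z_2\big),\qquad |\ga|\geq|\gb|>1,\quad \gl\geq0,\quad \gl(\ga-\gb^m)=0,
\end{align}
and $m$ is a positive integer. Here $\gamma_\gl$ is the inverse of the usual contraction. The surface has \emph{class $1$} if $\gl=0$, and \emph{class $0$} otherwise. It contains the elliptic curve $E=\{z_2=0\}$. Set $a=\log|\ga|$ and $b=\log|\gb|$, define $\tau_*:W\to\mathbb R$ by
\begin{align*}
e^{-2a\tau_*}|z_1|^2+e^{-2b\tau_*}|z_2|^2=1,
\end{align*}
and consider the metric on $M_0$ given by
\begin{align}\label{f:omegastar}
\gw_*=\ii\;\frac{a^{-1}e^{-2a\tau_*}dz_1\wedge d\bar z_1+b^{-1}e^{-2b\tau_*}dz_2\wedge d\bar z_2}{a\,e^{-2a\tau_*}|z_1|^2+b\,e^{-2b\tau_*}|z_2|^2}.
\end{align}
By Cheeger-Gromov convergence we mean smooth convergence of both the metric and the complex structure, after pullback by diffeomorphisms from a fixed compact manifold.

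\begin{thm}\label{t:main}
Let $(M^4,J)$ be a Hopf surface and let $\gw_0$ be any pluriclosed metric on $M$. The solution $\gw_t$ of pluriclosed flow with this initial condition exists on $[0,\infty)$, and converges to a steady soliton in the Cheeger-Gromov sense as $t\to\infty$.

More precisely, suppose $M=M_\gl$ is primary and $\gw_0$ is scaled so that $\int_E\gw_0=4\pi/a$. Then the limit is $(M_0,\gw_*)$. There are linear maps $A_t$ such that $A_t^{-1}\gamma_\gl A_t=\gamma_{\gl(t)}$ and $A_t^*\gw_t\to\gw_*$ in $C^\infty_{\mathrm{loc}}(W)$, with the following properties.
\begin{enumerate}
\item If $\gl=0$, then $A_t=e^{-abt/2}A$ for a fixed linear automorphism $A$ of $M$, and the convergence is exponential.
\item If $\gl>0$ and $m\geq2$, then $A_t=e^{-abt/2}A$ for a fixed diagonal matrix $A$, the convergence is exponential, and $\gl(t)$ is a constant multiple of $e^{-(m-1)abt/2}$.
\item If $\gl>0$ and $m=1$, then $A_t^*\gw_t=\gw_*+O(t^{-1/2})$, and $C^{-1}t^{-1/2}\leq\gl(t)\leq Ct^{-1/2}$ for $t\geq1$.
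\end{enumerate}
\end{thm}

\begin{rmk}\label{r:intro}
\begin{enumerate}
\item For arbitrary initial data, global existence and convergence were proved by Garcia-Fernandez, Jordan and Streets \cite{GJS} when $\gl=0$ and $|\ga|=|\gb|$. In that case $\gw_*$ is a Bismut-flat fixed point of the flow. Earlier, Boling \cite{Boling} treated locally homogeneous metrics, and Streets and Ustinovskiy \cite{SU21} treated $T^3$-invariant odd-type generalized K\"ahler metrics on class $1$ surfaces. Stability of solitons is studied in \cite{Lee}. To our knowledge even global existence was open for general initial data when $|\ga|\neq|\gb|$ or $\gl\neq0$.
\item The proof uses neither the existence nor the uniqueness of solitons. On primary Hopf surfaces it implies the existence theorem of \cite{St19} and the uniqueness and nonexistence theorems of \cite{ZZ} (see Remark \ref{r:classification}). In particular $\gw_*$ is the soliton of \cite{St19,SU21}, up to scaling and automorphisms. The function $\tau_*$ appears in the work of Gauduchon and Ornea \cite{GO}.
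\item Parts (2) and (3) show that the jump of complex structure suggested in (\cite{St19} Remark 1.2) takes place for every initial metric on a class $0$ surface.
\end{enumerate}
\end{rmk}

The proof has two phases. We start from the discovery in \cite{GJS}, with precursors in \cite{StBI,JS}, that pluriclosed flow is a Hermitian-Yang-Mills flow for a generalized metric on a holomorphic Courant algebroid. On a Hopf surface we express this as a pair of Hermitian-Yang-Mills flows on the tangent bundle of $W$. The estimates of \cite{GJS} compare with a flat background metric on $M$, which is not available in general. We instead twist the flat structure of $W$ by a solution $\tau$ of the heat equation with $\tau\circ\gamma_\gl=\tau+1$. The maximum principle on $W$ then controls the metric in terms of $\tau$, and this gives global existence.

The second phase makes the estimates uniform in time, modulo linear maps. There are two difficulties. In class $0$ the off-diagonal term of $\gamma_\gl$ lets the estimates deteriorate like a power of $t$. We show that this term decays, at a rate which depends on those same estimates, and we close the loop by a bootstrap. Secondly, local control of the geometry does not bound the diameter. When $\ga\neq\gb$ we bound it using a minimum principle on a moving domain. When $\ga=\gb$ we view the conformal class of the metric as a map into hyperbolic space and use a barrier.

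Streets (\cite{St26} Theorem 1.3) has recently shown that on a compact K\"ahler manifold with $c_1=0$, every solution of pluriclosed flow is global and converges to a Calabi-Yau metric. Together with Theorem \ref{t:main}, this determines the surfaces on which the unnormalized flow converges.

\begin{cor}\label{c:main}
For a compact complex surface $(M^4,J)$ the following are equivalent.
\begin{enumerate}
\item Some solution of pluriclosed flow on $M$ is global and has a Cheeger-Gromov limit along a sequence $t_j\to\infty$.
\item Every solution is global and converges to a steady soliton in the Cheeger-Gromov sense.
\item $M$ is a Hopf surface, or a K\"ahler surface with $c_1=0$ in $H^2(M,\mathbb R)$.
\end{enumerate}
\end{cor}

The paper is organized as follows. In \S\ref{s:background} we fix conventions and record the basic evolution equations. In \S\ref{s:reduction} we construct the pair of Hermitian-Yang-Mills flows, and in \S\ref{s:existence} we prove global existence. Convergence is shown for $\ga\neq\gb$ in \S\ref{s:distinct} and for $\ga=\gb$ in \S\ref{s:equal}. The main proofs are assembled in \S\ref{s:proofs}.

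\section{Background}\label{s:background}

\subsection{Pluriclosed flow on surfaces}

For $\gw=\ii g_{i\bar j}dz_i\wedge d\bar z_j$ let $T_{ik\bar l}=\del_ig_{k\bar l}-\del_kg_{i\bar l}$ be the Chern torsion, and let $\theta=\theta_idz_i$ with $\theta_i=g^{k\bar l}T_{ik\bar l}$. We normalize time so that pluriclosed flow reads
\begin{align}\label{f:PCF1}
\del_tg_{i\bar j}=\del_i\del_{\bar j}\log\det g-\del_{\bar j}\theta_i-\del_i\overline{\theta_j}.
\end{align}
By \cite{ST10}, on a compact manifold this has a unique short time solution for pluriclosed initial data. Moreover the right side equals minus the second Chern-Ricci curvature plus $g^{k\bar l}g^{p\bar q}T_{ik\bar q}\overline{T_{jl\bar p}}$. On a surface the last term is $|\theta|^2g_{i\bar j}$, so that in matrix notation
\begin{align}\label{f:PCF2}
g^{-1}\del_tg=g^{k\bar l}\del_{\bar l}(g^{-1}\del_kg)+|\theta|^2\Id.
\end{align}
A compact pluriclosed metric solves (\ref{f:soliton}) for some $f$ if and only if it evolves by pullback by biholomorphisms. One direction follows from the gradient property \cite{ST13}, and the other is (\cite{SU22} Proposition 4.1).

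We write $\Box=\del_t-g^{k\bar l}\del_k\del_{\bar l}$. Norms of differential forms are taken with respect to $g=g_t$ unless stated otherwise. The letters $c,C$ denote positive constants which may depend on the initial data but not on time, and $X\asymp Y$ means $cY\leq X\leq CY$.

\subsection{Hermitian-Yang-Mills flow}

Fix a solution $g_t$ of pluriclosed flow on a complex surface.

\begin{defn}
A family $h_t$ of Hermitian metrics on a holomorphic vector bundle is an \emph{HYM flow} if, in holomorphic frames,
\begin{align}\label{f:HYM}
h^{-1}\del_th=g^{k\bar l}\del_{\bar l}(h^{-1}\del_kh).
\end{align}
\end{defn}

This condition is preserved by duals, tensor products, and multiplication by $e^f$ with $\Box f=0$. Let $\N$ denote the $(1,0)$ part of the Chern connection. In the Bochner formula for a smooth time-dependent section $s$, the curvature term cancels the time derivative of $h$, leaving
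\begin{align}\label{f:Bochner}
\Box|s|^2=-|\N s|^2-|\delb s|^2+2\Real\IP{\del_ts-g^{k\bar l}\N_k\del_{\bar l}s,\;s}.
\end{align}
In particular $\Box|s|^2=-|\N s|^2$ for a fixed holomorphic section. The next lemma is the Calabi-type inequality of \cite{JS,GJS}. We include the proof, since we need it for flat connections with nonunitary holonomy.

\begin{lemma}\label{l:Calabi}
Let $h$ be an HYM flow, and let $\gU=h^{-1}\del h$ be its connection form in a holomorphic frame, viewed as an endomorphism-valued $(1,0)$-form. Then $\Box|\gU|^2_{g,h}\leq0$.
\begin{proof}
By (\ref{f:HYM}) and the Bianchi identity,
\begin{align*}
\del_t\gU_i=\N_i(g^{k\bar l}\del_{\bar l}\gU_k)=g^{k\bar l}\N_k\del_{\bar l}\gU_i-g^{k\bar l}T_{ik}^p\del_{\bar l}\gU_p.
\end{align*}
In a unitary frame $\sum_p|T_{12}^p|^2=|\theta|^2$, so the last term has norm at most $|\theta||\delb\gU|$. By (\ref{f:PCF2}), formula (\ref{f:Bochner}) holds on $\Lambda^{1,0}\otimes\End$ with the extra term $-|\theta|^2|s|^2$. Hence
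\begin{align*}
\Box|\gU|^2\leq-|\delb\gU|^2+2|\theta||\delb\gU||\gU|-|\theta|^2|\gU|^2\leq0,
\end{align*}
as required.
\end{proof}
\end{lemma}

\begin{lemma}\label{l:halfspace}
Let $\eta_1,\eta_2$ be a holomorphic coframe of a rank two bundle. The metrics $h=y^{-1}|\eta_1-\xi\eta_2|^2+y|\eta_2|^2$ form an HYM flow if and only if
\begin{align}\label{f:halfspace}
\Box\log y=y^{-2}|\delb\xi|^2,\qquad \Box\xi=-2g^{k\bar l}\,\del_k\log y\;\del_{\bar l}\xi.
\end{align}
\begin{proof}
For $X=\del_t$ or $X=\del_k$ one has
\begin{align*}
h^{-1}Xh=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}\begin{pmatrix}-X\log y&-X\xi\\-y^{-2}X\bar\xi&X\log y\end{pmatrix}\begin{pmatrix}1&-\xi\\0&1\end{pmatrix}.
\end{align*}
Insert this into (\ref{f:HYM}) and conjugate away the outer factors. The diagonal entries give the first equation. The off-diagonal entries give the second equation and its conjugate.
\end{proof}
\end{lemma}

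\section{Reduction to a pair of Hermitian-Yang-Mills flows}\label{s:reduction}

Until \S\ref{s:proofs}, $M=M_\gl$ is a primary Hopf surface, $\gamma=\gamma_\gl$, and $g_t$ is a solution of pluriclosed flow on $M$, lifted to $W$. If $\gl=0$ we take $m=1$. We will use the standard facts that $b_2(M)=0$ and $h^{0,1}(M)=h^{2,1}(M)=1$ (see \cite{BHPV}). Note that $a=mb$ if $\gl\neq0$. Hence the holomorphic vector field
\begin{align*}
Z=az_1\del_1+bz_2\del_2
\end{align*}
descends to $M$, where it has no zeros.

\begin{prop}\label{p:pair}
After scaling $\gw_0$ by a positive constant, there are HYM flows $h,\til h$ on $T^{1,0}W$ such that
\begin{align}\label{f:pair}
g=\frac{h}{\til h(Z,Z)},\qquad\det h=\det\til h=1,\qquad\gamma^*h=e^{a+b}h,\qquad\gamma^*\til h=e^{a+b}\til h.
\end{align}
Furthermore $\max_M\tr_h\til h$ is nonincreasing. In particular $h\asymp\til h$ and $|Z|_g\asymp1$.
\begin{proof}
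Set $Y=(\det g)^{1/2}$, $\Omega=dz_1\wedge dz_2$ and $\nu=T_{12\bar l}\,d\bar z_l$, so that $\del\gw=\ii\,\Omega\wedge\nu$. The trace of (\ref{f:PCF2}) is
\begin{align}\label{f:logY}
\Box\log Y=|\theta|^2=Y^{-2}|\nu|^2,
\end{align}
and its tracefree part says that $h=g/Y$ is an HYM flow.

To define $\til h$, choose a smooth $(1,0)$-form $\eta$ on $M$ with $\eta(Z)=1$. Since $\del_{\bar l}\eta$ annihilates $Z$, we can write $\del_{\bar l}\eta=-\nu'_{\bar l}\,i_Z\Omega$, and $\Omega\wedge\nu'$ is a $\delb$-closed $(2,1)$-form on $M$. If $f\Omega$ is a $(2,0)$-form on $M$, then replacing $\eta$ by $\eta-f\,i_Z\Omega$ replaces $\nu'$ by $\nu'+\delb f$. The Dolbeault class of $\Omega\wedge\nu'$ is therefore nonzero. Indeed, otherwise $\eta$ could be chosen holomorphic, and it would extend over the origin, where $Z$ vanishes. The class of $\del\gw_0$ is also nonzero: if $\del\gw_0=\delb B$, then $\gw_0-B-\bar B$ is closed with positive square, contradicting $b_2=0$. As $h^{2,1}=1$, we can scale $\gw_0$ and choose $\eta$ so that $\nu'=u\nu$ at $t=0$, for a constant $u$ with $|u|=1$.

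By (\ref{f:PCF1}), $\del_t\nu=\delb r$, where $r=\del_2\theta_1-\del_1\theta_2$. The form $r\Omega=-\del\theta$ is defined on $M$. So we may evolve $\eta$ by $\del_t\eta=-ur\,i_Z\Omega$, and then $\eta(Z)=1$ and $\nu'=u\nu$ for all $t$. We have $\theta_1=g^{2\bar l}\nu_{\bar l}$ and $\theta_2=-g^{1\bar l}\nu_{\bar l}$, whence $g^{k\bar l}\theta_k\nu_{\bar l}=0$. Since $\del_kg^{k\bar l}=g^{k\bar l}(\theta_k-2\del_k\log Y)$, this gives
\begin{align}\label{f:r}
r=\del_k(g^{k\bar l}\nu_{\bar l})=g^{k\bar l}\big(\del_k\nu_{\bar l}-2\del_k\log Y\,\nu_{\bar l}\big).
\end{align}
Now set
\begin{align*}
\til h=Y^{-1}|\eta|^2+Y|i_Z\Omega|^2.
\end{align*}
Locally $\eta=\eta_1-\xi\,i_Z\Omega$, where $\eta_1$ is a fixed holomorphic form with $\eta_1(Z)=1$. Then $\delb\xi=u\nu$ and $\del_t\xi=ur$, so (\ref{f:logY}) and (\ref{f:r}) are the equations (\ref{f:halfspace}) with $y=Y$. Thus $\til h$ is an HYM flow. The identities (\ref{f:pair}) follow from $\eta\wedge i_Z\Omega=\Omega$, $\gamma^*\Omega=\ga\gb\,\Omega$ and $\gamma^*Y=e^{-(a+b)}Y$.

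Finally, $\tr_h\til h$ is the squared norm of the identity map from $(T^{1,0},h)$ to $(T^{1,0},\til h)$. It descends to $M$ and is a subsolution by (\ref{f:Bochner}).
\end{proof}
\end{prop}

We fix this scaling from now on. It is identified in \S\ref{s:proofs}.

\begin{defn}\label{d:admissible}
A change of coordinates $z=Az'$ is \emph{admissible} if $A$ is diagonal with positive entries or, when $\ga=\gb$, upper triangular with positive diagonal entries.
\end{defn}

If the diagonal entries are $d_1,d_2$, such a change preserves $Z$ and replaces $\gl$ by $\gl d_2^m/d_1$. It replaces $h$ and $\til h$ by $A^*h/\det A$ and $A^*\til h/\det A$.

\section{Global existence}\label{s:existence}

\subsection{The maximum principle on the universal cover}

\begin{defn}
A \emph{height function} is a real solution $\tau$ of $\Box\tau=0$ on $W$ with $\tau\circ\gamma=\tau+1$.
\end{defn}

To obtain one, choose any smooth $\tau_0$ with $\tau_0\circ\gamma=\tau_0+1$ and solve a linear parabolic equation on $M$ for $\tau-\tau_0$. We fix a height function $\tau$. Lemma \ref{l:Calabi} for the metric $e^\tau$ on the trivial line bundle gives $\Box|\del\tau|^2\leq0$, and so $|\del\tau|\leq L$ for a constant $L$. For $x\in\mathbb R$ and $t\geq t_0$ it follows that
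\begin{align}\label{f:barrier}
P_x:=(\tau-x)^2+6L^2(t-t_0)\quad\text{satisfies}\quad\Box P_x\geq4L^2,\qquad\Box P_x^2\geq0.
\end{align}
The function $e^{L^2t}\cosh\tau$ is a proper positive supersolution. Subtracting small multiples of it shows that the maximum principle holds on $W\times[t_0,t_1]$ for subsolutions of polynomial growth in $\tau$.

\begin{lemma}\label{l:twisted}
Let $s_0,s_1$ be sections of a Hermitian bundle over $W$, where the sections and the metric may depend on time. Suppose $|s_0+\tau s_1|$ and $|s_1|$ descend to $M$, and $\Box|s_0+xs_1|^2\leq0$ for every $x\in\mathbb R$. Then for $t\geq t_0$,
\begin{align*}
\max_{M\times\{t\}}|s_0+\tau s_1|\leq\max_{M\times\{t_0\}}|s_0+\tau s_1|+3L\sqrt{t-t_0}\max_{M\times\{t_0\}}|s_1|.
\end{align*}
\begin{proof}
Call the two maxima on the right $B_0$ and $B_1$. For $\kappa>0$, the inequality
\begin{align*}
|s_0+xs_1|^2\leq(1+\kappa)B_0^2+(1+\kappa^{-1})B_1^2P_x
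\end{align*}
holds at time $t_0$, hence at all later times by the maximum principle. At a given point $(z,t)$ choose $x=\tau(z,t)$ and minimize over $\kappa$.
\end{proof}
\end{lemma}

\subsection{A moving coframe}

Let $\gd=a-b$, and define
\begin{align*}
\gz_1&=e^{-a\tau}(z_1-\gl\tau z_2^m),&\vt_1&=e^{-a\tau}(dz_1-\gl m\tau z_2^{m-1}dz_2),&v_1&=\del_1,\\
\gz_2&=e^{-b\tau}z_2,&\vt_2&=e^{-b\tau}dz_2,&v_2&=\del_2+\gl m\tau z_2^{m-1}\del_1.
\end{align*}
Thus $\gz=\phi_{-\tau}(z)$ for the one-parameter group $\phi_s(z)=(e^{as}(z_1+\gl sz_2^m),e^{bs}z_2)$, and $\vt$ is the differential of $\phi_{-s}$ evaluated at $s=\tau$. Pullback by $\gamma$ multiplies $\gz_j$ and $\vt_j$ by constants of modulus one. Also $\vt_1(Z)=a\gz_1$ and $\vt_2(Z)=b\gz_2$. We define two metrics on $M$ by
\begin{align*}
\hat h=e^{-(a+b)\tau}h,\qquad\hat g=|\gz|^{-2}\big(\vt_1\otimes\bar\vt_1+\vt_2\otimes\bar\vt_2\big).
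\end{align*}
In the frame $(e^{a\tau}v_1,e^{b\tau}v_2)$ dual to $\vt$, the entries of $\hat h$ are
\begin{align*}
u_1=e^{\gd\tau}|v_1|_h^2,\qquad u_2=e^{-\gd\tau}|v_2|_h^2,\qquad\varphi=\IP{v_1,v_2}_h,\qquad\text{with}\quad u_1u_2=1+|\varphi|^2.
\end{align*}
By Proposition \ref{p:pair},
\begin{align}\label{f:gandh}
g\asymp\hat h/\hat h(Z,Z).
\end{align}
In particular, upper bounds for $u_1$ and $u_2$ imply $g\asymp\hat g$.

Since $v_1$ is holomorphic and $e^{\gd\tau}h$ is an HYM flow, $\max u_1$ is nonincreasing. To treat $u_2$ set
\begin{align*}
S(t)=\max_Mu_2^{1/2},\qquad\epsilon(t)=\gl\max_M|\gz_2|^{m-1}u_1^{1/2}.
\end{align*}
Apply Lemma \ref{l:twisted} to $s_0=\del_2$ and $s_1=\gl mz_2^{m-1}\del_1$, with the metric $e^{-\gd\tau}h$. As $\gd=(m-1)b$ when $\gl\neq0$, this gives
\begin{align}\label{f:S}
S(t)\leq S(t_0)+3mL\,\epsilon(t_0)\sqrt{t-t_0}.
\end{align}

Next let $\gU^x$ be the connection form of $h$ in the holomorphic frame $(\del_1,\del_2+\gl mxz_2^{m-1}\del_1)$. Then $\gU^x=\gU^0+x\Theta$, where
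\begin{align}\label{f:Theta}
\Theta=\gl m(m-1)z_2^{m-2}dz_2\otimes(dz_2\otimes\del_1),\qquad|\Theta|=\gl m(m-1)|\gz_2|^{m-2}|\vt_2|\,u_1.
\end{align}
Up to constant factors, $\gamma$ maps the frame with parameter $x$ to the frame with parameter $x+1$. So the norm of $\gU:=\gU^0+\tau\Theta$ descends to $M$, and Lemmas \ref{l:Calabi} and \ref{l:twisted} give
\begin{align}\label{f:Upsilon}
\max_{M\times\{t\}}|\gU|\leq\max_{M\times\{t_0\}}|\gU|+3L\sqrt{t-t_0}\max_{M\times\{t_0\}}|\Theta|.
\end{align}
We define $\til u_j,\til\varphi,\til\gU$ from $\til h$ in the same way, and they obey the same inequalities. A change of coordinates by $\diag(d_1,d_2)$ divides $\gz_j$ by $d_j$, multiplies $u_1$ by $d_1/d_2$ and $u_2$ by $d_2/d_1$, and preserves $|\gU|$.

\begin{lemma}\label{l:zeta}
Let $\chi_1=\vt_1-2a\gz_1\del\tau$ and $\chi_2=\vt_2-2b\gz_2\del\tau$. Then
\begin{align*}
\Box|\gz_1|^2&=-|\chi_1-\gl\gz_2^m\del\tau|^2-|\gl\gz_2^m\del\tau|^2+2\gl m\Real\big(\bar\gz_1\gz_2^{m-1}\IP{\chi_2,\del\tau}\big),\\
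\Box|\gz_2|^2&=-|\chi_2|^2.
\end{align*}
\begin{proof}
Apply (\ref{f:Bochner}) to $z_2$ with the metric $e^{-2b\tau}$, and to $s=z_1-\gl\tau z_2^m$ with the metric $e^{-2a\tau}$. In the latter case $e^{-a\tau}\N s=\chi_1-\gl\gz_2^m\del\tau$ and $e^{-a\tau}\delb s=-\gl\gz_2^m\delb\tau$. Since $\Box\tau=0$, we also have
\begin{align*}
e^{-a\tau}\big(\del_ts-g^{k\bar l}\N_k\del_{\bar l}s\big)=\gl e^{-a\tau}g^{k\bar l}\N_k(z_2^m)\del_{\bar l}\tau=\gl m\gz_2^{m-1}\IP{\chi_2,\del\tau},
\end{align*}
and the formula follows.
\end{proof}
\end{lemma}

\subsection{Estimates on bounded time intervals}

\begin{prop}\label{p:finite}
The solution exists on $[0,\infty)$. Moreover, suppose that at time $t_0$, for some admissible coordinates and some height function,
\begin{align}\label{f:hyp}
\gl,\ u_1,\ u_2,\ \tr_h\til h,\ |\del\tau|,\ |\gz|,\ |\gz|^{-1},\ |\gU|,\ |\til\gU|\ \leq\ \Lambda.
\end{align}
Then on each compact subset of $W$, the quantities $g,g^{-1},h,\til h,\tau$ are bounded for $t\in[t_0,t_0+3]$, and all of their derivatives are bounded for $t\in[t_0+1,t_0+3]$. The bounds depend only on $\Lambda,\ga,\gb,m$, the compact set and the order of the derivative.
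\begin{proof}
Assume (\ref{f:hyp}) and consider a bounded interval of existence $[t_0,t_0+T)$, allowing constants to depend on an upper bound for $T$. The maxima of $u_1$, $|\gz_2|$, $\tr_h\til h$ and $|\del\tau|$ are nonincreasing, and $u_2$ is bounded by (\ref{f:S}). Hence $g\asymp\hat g$, and $|\vt_j|+|\chi_j|\leq C|\gz|$. Lemma \ref{l:zeta} now gives $|\Box\log|\gz|^2|\leq C$, so $|\gz|\asymp1$. As $s\to-\infty$, $\phi_s$ tends to zero uniformly on bounded sets. Since $\gz=\phi_{-\tau}(z)$ and $z=\phi_\tau(\gz)$, we conclude that $\tau$ is bounded on compact subsets of $W$. So are $g,g^{-1},h$ and $\til h$.

By (\ref{f:Theta}) and (\ref{f:Upsilon}), $|\gU|$ and $|\til\gU|$ are bounded. Thus the first spatial derivatives of $h$ and $\til h$ are locally bounded. Both matrices solve
\begin{align}\label{f:system}
\Box h=-g^{k\bar l}\,\del_{\bar l}h\,h^{-1}\del_kh,
\end{align}
where $\Box$ is uniformly parabolic and the right side is bounded. The Krylov-Safonov estimate, applied to each entry, gives interior H\"older bounds for $h$ and $\til h$, and hence for $g$ by (\ref{f:pair}). Interior $L^p$ and Schauder estimates (see \cite{Lieberman}) then bound all derivatives of $h,\til h,g$ and $\tau$ away from $t=t_0$.

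Finally, (\ref{f:hyp}) holds at $t_0=0$ for some $\Lambda$. So the solution extends smoothly past any finite time.
\end{proof}
\end{prop}

We record two lemmas for use in the convergence proofs.

\begin{lemma}\label{l:Harnack}
Assume (\ref{f:hyp}), let $s=t_0+1$, and let $V$ be a real time-dependent vector field on $M$ with $|V|\leq\Lambda$. If $w\geq0$ and $(\Box-V)w\geq0$ on $M\times[s,s+2]$, then
\begin{align*}
\min_{M\times\{s+2\}}w\geq c\int_s^{s+1}\!\!\int_M\big(w+(\Box-V)w\big)\,dV_g\,dt,
\end{align*}
where $c>0$ depends only on $\Lambda,\ga,\gb,m$.
\begin{proof}
A fixed compact connected subset of $W$ surjects onto $M_\gl$ for all $\gl\leq\Lambda$. By Proposition \ref{p:finite} and the lower bound for fundamental solutions of uniformly parabolic operators \cite{Aronson}, the fundamental solution of $\Box-V$ from any time in $[s,s+1]$ to time $s+2$ is uniformly positive on $M\times M$. Now apply Duhamel's formula.
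\end{proof}
\end{lemma}

\begin{lemma}\label{l:bootstrap}
Suppose that for each $q\in[0,\frac12]$, a bound $S\leq C(1+t)^q$ implies a bound
\begin{align}\label{f:bootstrap}
\epsilon(t)\leq C'\exp\Big(-c'\int_0^t(1+s)^{-2q}ds\Big)
\end{align}
for some $c',C'>0$. Then $S$ is bounded and $\epsilon$ decays exponentially.
\begin{proof}
By (\ref{f:S}) we may take $q=\frac12$. So $\epsilon\leq C(1+t)^{-c}$ for some $c\in(0,\frac12)$. Summing (\ref{f:S}) over dyadic intervals shows that we may take $q=\frac12-c$. Then $\epsilon$ decays faster than any power of $t$, and summing again shows that we may take $q=0$.
\end{proof}
\end{lemma}

\section{Convergence for distinct eigenvalues}\label{s:distinct}

In this section we assume $\ga\neq\gb$. Thus either $\gl=0$, or $m\geq2$ and $\gd>0$.

\subsection{Uniform estimates}

\begin{prop}\label{p:uniform}
For all time, $u_1,u_2,|\gU|,|\til\gU|\leq C$ and $|\gz|\leq Ce^{-ct}$.
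\begin{proof}
Suppose $S\leq C(1+t)^q$ with $q\in[0,\frac12]$. Given $\varrho\in(0,1)$, choose $\kappa=\kappa_0(1+t)^{-2q}$ with $\kappa_0>0$ so small that $\kappa u_2\leq\varrho$. Set
\begin{align*}
F=\kappa|\gz_1|^2+|\gz_2|^2,\qquad G=\kappa|\chi_1|^2+|\chi_2|^2,\qquad N=\hat h(Z,Z).
\end{align*}
The constants in the next four displays do not depend on $\varrho$. Since $\kappa$ is nonincreasing and $|\gz_2|\leq C$, Lemma \ref{l:zeta} gives
\begin{align}\label{f:F}
\Box F\leq-\tfrac12\kappa|\chi_1|^2-|\chi_2|^2+C\kappa|\gz_1||\chi_2|\leq-\tfrac12G+C\kappa^2|\gz_1|^2.
\end{align}
To bound $G$ from below we use a combination of the $\chi_j$ from which $\del\tau$ cancels:
\begin{align}\label{f:psi}
\psi:=a\gz_1\chi_2-b\gz_2\chi_1=a\gz_1\vt_2-b\gz_2\vt_1=i_Z(\vt_1\wedge\vt_2).
\end{align}
We have $|\psi|^2_{\hat h}=N$, so $|\psi|_g^2\asymp N^2$ by (\ref{f:gandh}). The Cauchy-Schwarz inequality then gives $N^2\leq C\kappa^{-1}FG$. Also $|\vt_1|_{\hat h}^2=u_2$ and $|\vt_2|^2_{\hat h}=u_1$, so evaluating these forms on $Z$ gives
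\begin{align*}
N\geq\max\big\{a^2|\gz_1|^2/u_2,\ b^2|\gz_2|^2/u_1\big\}\geq c\big(\varrho^{-1}\kappa|\gz_1|^2+|\gz_2|^2\big)\geq cF.
\end{align*}
Therefore
\begin{align*}
G\geq c\kappa N\geq c\kappa\big(\varrho^{-1}\kappa|\gz_1|^2+|\gz_2|^2\big).
\end{align*}
For small $\varrho$, (\ref{f:F}) becomes $\Box F\leq-c\kappa F$. Hence $F\leq C\exp(-c\int_0^t\kappa)$. As $\gl=0$ or $m\geq2$, this implies (\ref{f:bootstrap}). By Lemma \ref{l:bootstrap}, $S$ is bounded, and the case $q=0$ gives $|\gz|\leq Ce^{-ct}$.

Now $g\asymp\hat g$, so $|\Theta|\leq C\gl|\gz|^{m-1}\leq Ce^{-ct}$. Summing (\ref{f:Upsilon}) over unit intervals bounds $|\gU|$, and likewise $|\til\gU|$.
\end{proof}
\end{prop}

In particular $|\vt_j|+|\chi_j|\leq C|\gz|$ for all time. By the definition of $\gz$ and Lemma \ref{l:zeta},
\begin{align}\label{f:approx}
\del|\gz_j|^2=\bar\gz_j\chi_j+O(e^{-ct}|\gz|^2),\qquad\Box|\gz_j|^2=-|\chi_j|^2+O(e^{-ct}|\gz|^2).
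\end{align}

\subsection{The diameter bound}

\begin{prop}\label{p:diameter}
Let $\mu(t)=\max_M|\gz_2|$. Then $|\gz|\asymp\mu(t)$ on $M\times[0,\infty)$.
\begin{proof}
If $\gd=0$, then $\gl=0$ and $\hat g=|dz|^2/|z|^2$ is a fixed metric. The claim follows since $\log|\gz|$ has bounded gradient. So assume $\gd>0$.

\emph{Step 1: $|\gz|\leq C\mu$.} Fix a time and a point, and let $x$ and $w$ be the values of $\tau$ and $\gz$ there. Along the path $z(s)=\phi_x(w_1,w_2+s)$, $0\leq s\leq|w|/2$, we have
\begin{align*}
\gz=\phi_{x-\tau}(w_1,w_2+s),\qquad\vt(z')=d\phi_{x-\tau}(0,1).
\end{align*}
Recall that $|w|\leq C$. As long as $|\tau-x|\leq1$ we get $|\gz|\geq c|w|$ and $|\vt(z')|\leq C$, and hence $|d\tau/ds|\leq C|z'|_{\hat g}\leq C/|w|$. So $|\tau-x|\leq1$ persists on an interval $[0,c|w|]$. At one of its endpoints $|\gz_2|\geq c'|w|$, which proves the claim.

\emph{Step 2: there are $r_0,t_1>0$ such that $|\gz_2|\geq c\mu$ wherever $r:=|\gz_1/\gz_2|\leq r_0$ and $t\geq t_1$.} Every point of $M\setminus E$ has a lift to the slab $\{1\leq|z_2|\leq e^b\}$. On this slab $|\gz_2|\asymp e^{-b\tau}$, so $\tau\to\infty$ uniformly as $t\to\infty$. Furthermore $|\del_1|_g\leq Ce^{-a\tau}/|\gz_2|\leq Ce^{-\gd\tau}$, and so $|\del_1e^{\gd\tau}|\leq C$. Since $|z_1|\leq C(re^{\gd\tau}+|\tau|)$, integration in $z_1$ gives
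\begin{align}\label{f:slab}
\big|e^{\gd(\tau(0,z_2)-\tau(z))}-1\big|\leq C|z_1|e^{-\gd\tau(z)}\leq C_1r(z)+\tfrac14
\end{align}
for $t\geq t_1$, with $t_1$ large. The line $\{z_1=0\}$ is tangent to $Z$, and $|Z|_g\leq C$, so $|\tau(0,z_2)-\tau(0,1)|\leq C$.

At a maximum point of $|\gz_2|$ we have $r\leq C$ by Step 1. There (\ref{f:slab}) gives $\tau\geq\tau(0,1)-C$, so that $\mu\leq Ce^{-b\tau(0,1)}$. At a point with $r\leq r_0:=1/(4C_1)$, (\ref{f:slab}) gives $\tau\leq\tau(0,1)+C$. Hence $|\gz_2|\geq c\mu$ there.

\emph{Step 3: the region $r\geq r_0$.} Fix $t_2\geq t_1$ and consider the compact set $\{|\gz_1|\geq r_0|\gz_2|\}\subset M\times[t_1,t_2]$. On it $|\gz_1|\asymp|\gz|$, so (\ref{f:approx}) gives
\begin{align*}
\Box\log|\gz_1|^2=\frac{\Box|\gz_1|^2}{|\gz_1|^2}+\frac{\big|\del|\gz_1|^2\big|^2}{|\gz_1|^4}\geq-Ce^{-ct}.
\end{align*}
The right side is integrable in time. The function $\mu$ is nonincreasing, so by Step 2 we have $|\gz_1|\geq c\mu(t)\geq c\mu(t_2)$ where $r=r_0$. At $t=t_1$ we also have $|\gz_1|\geq c\mu(t_1)\geq c\mu(t_2)$, by compactness. The minimum principle gives $|\gz_1|\geq c\mu(t_2)$ on the whole set, with $c$ independent of $t_2$. This proves the proposition for $t\geq t_1$, and for $t\leq t_1$ it holds by compactness.
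\end{proof}
\end{prop}

By Propositions \ref{p:uniform} and \ref{p:diameter}, at every time $t_0$ the \emph{dilated coordinates} $z=\mu(t_0)z'$ satisfy (\ref{f:hyp}), with $\Lambda$ independent of $t_0$. In these coordinates $\gl$ becomes $\gl\mu(t_0)^{m-1}=O(e^{-ct_0})$. Thus Proposition \ref{p:finite} and Lemma \ref{l:Harnack} apply uniformly in time.

\subsection{Identification of the limit}

\begin{prop}\label{p:diagonal}
There is a constant $c_1>0$ such that $(u_1,u_2,\varphi)$ and $(\til u_1,\til u_2,\til\varphi)$ both converge uniformly and exponentially to $(c_1,c_1^{-1},0)$.
\begin{proof}
Measure and differentiate $v_1$ using $e^{\gd\tau}h$, and $v_2$ using $e^{-\gd\tau}h$. Let $G_j=|\N v_j|^2+|\delb v_j|^2$. We have
\begin{align*}
\del_tv_2-g^{k\bar l}\N_k\del_{\bar l}v_2=-\gl m\,g^{k\bar l}\N_k(z_2^{m-1}\del_1)\,\del_{\bar l}\tau,
\end{align*}
whose norm is $O(e^{-ct})$, as one sees in dilated coordinates. Hence (\ref{f:Bochner}) gives
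\begin{align}\label{f:uj}
\Box u_j\leq-G_j+Ce^{-ct}.
\end{align}
For the unitary connection $D=d+\gd(\del\tau-\delb\tau)$ we have
\begin{align*}
D\varphi=\IP{\N v_1,v_2}_h+\IP{v_1,\N v_2+\delb v_2}_h,\qquad\text{so}\qquad|D\varphi|^2\leq C(G_1+G_2).
\end{align*}

We claim that $\int_M|\varphi|^2\leq C\int_M|D\varphi|^2$ for $t\geq1$. If not, take a sequence of times along which this fails, normalize $\varphi$ in $L^2$, and pass to a limit in dilated coordinates. We obtain a limit $\gamma$ of the form (\ref{f:gamma}), a limit $\tau$ with $\tau\circ\gamma=\tau+1$, and a nonzero function $\varphi$ on $W$ with $D\varphi=0$ and $\ga\bar\gb\,\varphi\circ\gamma=|\ga\gb|\varphi$. If $\gd=0$ then $\varphi$ is constant, which forces $\ga=\gb$. If $\gd>0$ then $D$ is flat, so $\tau$ is pluriharmonic. It then extends over the origin by Hartogs' theorem, contradicting $\tau\circ\gamma=\tau+1$. This proves the claim.

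Let $U_j(t)=\max_Mu_j\asymp1$ and $\Pi=U_1U_2-1\geq|\varphi|^2$. Fix $s\geq1$, and let $\varepsilon=Ce^{-cs}$ with the constants of (\ref{f:uj}). On $[s,s+2]$ the functions $w_j=U_j(s)-u_j+\varepsilon(t-s)$ satisfy $\Box w_j\geq G_j$ and $w_j\geq0$. Pointwise, $\Pi(s)\leq|\varphi|^2+C(w_1+w_2)$. The claim and Lemma \ref{l:Harnack} now give
\begin{align*}
\Pi(s)&\leq C\sum_j\int_s^{s+1}\!\!\int_M(w_j+G_j)\leq C\sum_j\big(U_j(s)-U_j(s+2)+2\varepsilon\big)\\
&\leq C\big(\Pi(s)-\Pi(s+2)\big)+C'\varepsilon.
\end{align*}
The last step uses that both summands are nonnegative and $U_j\asymp1$. Thus $\Pi$, and with it $\varphi$, decays exponentially. By (\ref{f:uj}), for $t'\geq t$,
\begin{align*}
U_1(t)\geq u_1(\cdot,t')\geq\frac1{U_2(t')}\geq\frac{1}{U_2(t)+Ce^{-ct}}\geq U_1(t)-C'e^{-c't}.
\end{align*}
So $u_1$ converges exponentially to a constant $c_1$, and $u_2$ to $c_1^{-1}$. The same argument applies to $\til h$, with a constant $\til c_1$.

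It remains to show $c_1=\til c_1$. Along a sequence $t_j\to\infty$, the metrics in dilated coordinates converge to a pluriclosed metric on $M_0$. By (\ref{f:pair}), this metric has $|Z|^2=c_1/\til c_1$ on $\{z_2=0\}$ and $|Z|^2=\til c_1/c_1$ on $\{z_1=0\}$. The complex flow of $Z$ has compact closure in $\operatorname{Aut}(M_0)$, and averaging over this torus preserves both values. For a $Z$-invariant metric, in local coordinates with $Z=\del_1$, the pluriclosed condition reads $\del_2\del_{\bar2}g_{1\bar1}=0$. So $|Z|^2$ is pluriharmonic and hence constant, as observed in \cite{St19,SU21}. Therefore $c_1=\til c_1$.
\end{proof}
\end{prop}

\begin{prop}\label{p:distinct}
There is a positive diagonal matrix $A$ such that $(e^{-abt/2}A)^*\gw_t\to\gw_*$ exponentially in $C^\infty_{\mathrm{loc}}(W)$.
\begin{proof}
After a diagonal change of coordinates we may assume $c_1=\sqrt{b/a}$. Let $\sigma=a|\gz_1|^2+b|\gz_2|^2$. By (\ref{f:pair}) and Proposition \ref{p:diagonal},
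\begin{align}\label{f:model}
g=\sigma^{-1}\big(a^{-1}\vt_1\otimes\bar\vt_1+b^{-1}\vt_2\otimes\bar\vt_2\big)+O(e^{-ct}),
\end{align}
where the error is measured by $g$. It remains to determine $\tau$. Let $\rho=\log|\gz|^2$. By (\ref{f:approx}),
\begin{align*}
\Box\rho&=-|\gz|^{-2}\big(|\chi_1|^2+|\chi_2|^2\big)+|\del\rho|^2+O(e^{-ct}),\\
2\sigma\del\tau&=\bar\gz_1\vt_1+\bar\gz_2\vt_2-|\gz|^2\del\rho+O(e^{-ct}|\gz|^2).
\end{align*}
Substitute the second equation into the definition of $\chi_j$. With $\psi$ as in (\ref{f:psi}), we obtain
\begin{align*}
(\chi_1,\chi_2)=\sigma^{-1}(-\bar\gz_2\psi,\ \bar\gz_1\psi)+O\big(|\gz|(|\del\rho|+e^{-ct})\big).
\end{align*}
By (\ref{f:model}), $|\psi|^2=ab\,\sigma^2(1+O(e^{-ct}))$. Since $|\del\rho|\leq C$, it follows that
\begin{align*}
|\Box\rho+ab|\leq C\big(|\del\rho|+e^{-ct}\big).
\end{align*}
Thus $f=\rho+abt$ satisfies $|(\Box-V)f|\leq Ce^{-ct}$ for a uniformly bounded vector field $V$. Apply Lemma \ref{l:Harnack} to $\max f(s)-f$ and to $f-\min f(s)$, after adding $Ce^{-cs}(t-s)$ to each. This gives
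\begin{align*}
\osc f(s+2)\leq(1-c)\osc f(s)+Ce^{-cs},
\end{align*}
so $\osc f$ decays exponentially. Up to exponentially small errors, $\max f$ is nonincreasing and $\min f$ is nondecreasing. Hence $f$ converges exponentially to a constant $f_\infty$.

Now use the coordinates $z=e^{(f_\infty-abt)/2}z'$ at time $t$. In these, $|\gz|^2=1+O(e^{-ct})$ and $\gl=O(e^{-ct})$. So $\tau=\tau_*+O(e^{-ct})$ on compact sets, and (\ref{f:model}) gives exponential convergence to $\gw_*$ in $C^0_{\mathrm{loc}}$. These coordinates differ by a bounded factor from the dilated coordinates at time $t-1$. Thus all derivatives are locally bounded, and interpolation finishes the proof.
\end{proof}
\end{prop}

\section{Convergence for equal eigenvalues}\label{s:equal}

In this section we assume $\ga=\gb$. Then $m=1$, $\gd=0$ and $\Theta=0$, and we have
\begin{align}\label{f:equal}
Z=a(z_1\del_1+z_2\del_2),\qquad g\asymp\frac{h}{h(z,z)},\qquad g_*=\frac{|dz|^2}{a^2|z|^2}.
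\end{align}
By Lemma \ref{l:Calabi}, $K(t)=\max_M(|\gU|^2+|\til\gU|^2)^{1/2}$ is nonincreasing. Write
\begin{align*}
h=y^{-1}|dz_1-\xi dz_2|^2+y|dz_2|^2,\qquad\text{so that}\qquad u_1=\frac1y,\quad u_2=y+\frac{|\xi-\gl\tau|^2}{y}.
\end{align*}
The functions $y$ and $\xi-\gl\tau$ descend to $M$. We regard $h=(\xi,y)$ as a map from $W$ to the upper half space model of hyperbolic $3$-space, with distance $d$. By the formula in the proof of Lemma \ref{l:halfspace}, this map is $CK$-Lipschitz with respect to $g$. Set
\begin{align*}
y_-(t)=\min_My(\cdot,t),\qquad y_E(t)=y((1,0),t).
\end{align*}
The function $y_-$ is nondecreasing, and $\epsilon=\gl y_-^{-1/2}$.

Given a time and a point $z_0\in W$, there is a unique admissible change of coordinates after which $h(z_0)=\Id$ and $|z_0|=1$. We call these coordinates \emph{centered at $z_0$}, or just \emph{centered} if $z_0=(1,0)$. This change divides $y$, $\gl$ and $z_1/z_2-\xi$ by $y(z_0)$. The quantities $y_-,y_E,S,\epsilon$ always refer to the original coordinates and height function.

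\subsection{The diameter bound along a sequence}

\begin{lemma}\label{l:hyperbolic}
There are constants $R,c>0$ such that the following hold at every time.
\begin{enumerate}
\item If $|z_1-\xi z_2|\geq Ry|z_2|$ at a point, then $y\geq c\,y_E$ there.
\item If $y_E\leq By_-$, then (\ref{f:hyp}) holds in centered coordinates, after adding a constant to $\tau$, with $\Lambda$ depending on $B$ but not on the time.
\end{enumerate}
\begin{proof}
Use coordinates centered at some $z_0$. Where $d(h,\Id)\leq1$ and $|z-z_0|\leq\frac12$, the metric $g$ is comparable to the Euclidean one. By continuity along segments, there is a uniform $r_0\in(0,\frac12)$ such that $d(h,\Id)\leq1$ on the ball $|z-z_0|\leq r_0$. Also, since $|Z|_g\leq C$,
\begin{align}\label{f:lines}
d\big(h(sz),h(z)\big)\leq C\big(1+\big|\log|s|\big|\big),\qquad s\in\mathbb C^*.
\end{align}
As $\log y$ is $1$-Lipschitz on hyperbolic space, it has bounded oscillation on that ball and on $E$.

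For (1) take $R=1/r_0$. In coordinates centered at the given point the hypothesis gives $|z_2|\leq r_0$. So the ball meets $E$, and (1) follows.

For (2), in centered coordinates we have $z_0=(1,0)$ and $y\geq1/B$. The map $h$ is bounded on the disc $\{z_1=1,\ |z_2|\leq r_0\}$. By (\ref{f:equal}), $|\del_1|_g\leq C/(y|z_2|)$, so $h$ is also bounded on the disc $\{|z_1|\leq1,\ z_2=r_0\}$. Every complex line through the origin meets one of these discs. By (\ref{f:lines}), $h$ is bounded on compact subsets of $W$. The same then holds for $g$, and for $\tau-\tau(z_0)$. As the new parameter $\gl/y_E$ is bounded, (\ref{f:hyp}) follows.
\end{proof}
\end{lemma}

\begin{prop}\label{p:liminf}
If $\gl>0$, then $\liminf_{t\to\infty}y_E/y_-<\infty$.
\begin{proof}
Suppose that $y_E/y_-\to\infty$. We verify the hypothesis of Lemma \ref{l:bootstrap}. So assume $S\leq\bar S:=C(1+t)^q$. Fix a large time $t_0$, let $y_0=y_-(t_0)$, and consider the closed set
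\begin{align*}
\mathcal D=\{y\leq4y_0\}\subset M\times[t_0,\infty).
\end{align*}
Since $y_E(t)/y_0\geq y_E(t)/y_-(t)$ is large, Lemma \ref{l:hyperbolic} (1) shows that $z_2\neq0$ and $|z_1/z_2-\xi|<Ry$ on $\mathcal D$.

The function $f=\Imag(z_1/z_2)$ is well defined and pluriharmonic on $M\setminus E$. On $\mathcal D$ it satisfies
\begin{align*}
|f|\leq Ry+|\xi-\gl\tau|\leq C\sqrt{yu_2}\leq C'\sqrt{y_0}\,\bar S(t)=:\ell(t).
\end{align*}
The form $z_2dz_1-z_1dz_2$ has squared $h$-norm $h(z,z)$. So (\ref{f:equal}) gives $|\del f|\asymp h(z,z)/|z_2|^2\geq y\geq y_0$. As $y_0\geq y_-(0)$, we get $|\del f|^2/\ell^2\geq c_0\bar S^{-2}$ with $c_0$ independent of $t_0$. Since $\ell$ is nondecreasing, the function
\begin{align*}
w=\exp\Big(-c_0\int_{t_0}^t\bar S^{-2}\Big)\cos(f/\ell)
\end{align*}
is a positive supersolution on $\mathcal D$. The subsolution $y_0u_1-\frac14$ vanishes where $y=4y_0$, and at $t=t_0$ it is at most $\frac34<2\cos1$. So it is at most $2w$ on $\mathcal D$. Hence
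\begin{align*}
\frac{y_0}{y_-(t)}\leq\frac14+2\exp\Big(-c_0\int_{t_0}^t\bar S^{-2}\Big).
\end{align*}
Thus, for large times, $y_-$ at least doubles whenever $c_0\int_0^t\bar S^{-2}$ increases by $\log8$. This proves (\ref{f:bootstrap}).

By Lemma \ref{l:bootstrap}, $S$ is bounded and $y_-\to\infty$. This contradicts $y\leq u_2\leq S^2$.
\end{proof}
\end{prop}

\subsection{Rates of convergence}

\begin{prop}\label{p:rates}
If $\gl=0$, then $K\leq Ce^{-ct}$. If $\gl>0$, then $K\leq Ct^{-1/2}$ and $y\asymp t^{1/2}$ for $t\geq1$.
\begin{proof}
Let $e_1,e_2$ be a constant basis of $\mathbb C^2$ with determinant of modulus one, and let $N=|e_1|_h^2+|e_2|_h^2\geq2$. The eigenvalues of $h$ in this basis are at least $1/N$, so (\ref{f:Bochner}) gives $\Box N=-\sum_j|\gU e_j|^2\leq-|\gU|^2/N$. Together with Lemma \ref{l:Calabi} this yields, for $t\geq t_0$,
\begin{align}\label{f:Bernstein}
\Box\big(N^2+2(t-t_0)|\gU|^2\big)\leq0.
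\end{align}
The same holds for $\til h$.

Suppose $\gl=0$. Then $u_1$ and $u_2$ are bounded, so $g\asymp g_*$. Choose $e_1,e_2$ orthonormal for $h$ at one point at time $t_0$. At that time $N=2\cosh d(h,h_0)\leq2+CK(t_0)^2$, where $h_0$ is the value of $h$ at the chosen point. By (\ref{f:Bernstein}) and its analogue for $\til h$, we get $(t-t_0)K(t)^2\leq CK(t_0)^2$. So $K$ decays exponentially.

Now suppose $\gl>0$, and let $t_0$ be a time at which $y_E\leq By_-$. We claim that, with constants depending on $B$,
\begin{gather}
K(t)^2\leq\frac{C}{t-t_0}\qquad\text{for }0<t-t_0\leq y_-(t_0)^2,\label{f:Kdecay}\\
y_-(t_0+3)^2\geq y_-(t_0)^2+c.\label{f:ygrowth}
\end{gather}
Use the coordinates and height function of Lemma \ref{l:hyperbolic} (2), whose parameter is $\gl'=\gl/y_E(t_0)$. For $x\in\mathbb R$ take $e_1=\del_1$ and $e_2=\del_2+\gl'x\del_1$. At time $t_0$ we have $N\leq C(1+\gl'^2(\tau-x)^2)$. By (\ref{f:barrier}), (\ref{f:Bernstein}) and the maximum principle on $W$,
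\begin{align*}
2(t-t_0)|\gU|^2\leq C(1+\gl'^4P_x^2).
\end{align*}
Taking $x=\tau(z,t)$, and arguing likewise for $\til h$, proves (\ref{f:Kdecay}).

For (\ref{f:ygrowth}), note that $[\delb\tau]\neq0$ in $H^{0,1}(M)$, since by Hartogs' theorem no holomorphic function $F$ on $W$ has $F\circ\gamma=F+1$. We saw in Proposition \ref{p:pair} that $[\del\gw]\neq0$ in $H^{2,1}(M)$. Both classes are independent of time and both spaces are one-dimensional. By Serre duality, $I=\int_M\delb\tau\wedge\del\gw$ is a nonzero constant. As $\xi-\gl'\tau$ is a function on $M$, we have $\int_M\delb\xi\wedge\del\gw=\gl'I$. On $[t_0+1,t_0+3]$, Proposition \ref{p:finite} bounds $y$, $|\del\gw|$ and the volume. So by (\ref{f:halfspace}) and the Cauchy-Schwarz inequality,
\begin{align*}
\int_M\Box\log y\;dV_g=\int_My^{-2}|\delb\xi|^2dV_g\geq c\gl'^2\geq c'y_-(t_0)^{-2}.
\end{align*}
The left side does not depend on the admissible coordinates. Lemma \ref{l:Harnack}, applied to $\log(y/y_-(t_0))$ in the original coordinates, gives $\log y_-(t_0+3)\geq\log y_-(t_0)+cy_-(t_0)^{-2}$. This implies (\ref{f:ygrowth}).

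By Proposition \ref{p:liminf}, these two estimates hold with a fixed $B$ along a sequence of times tending to infinity. By monotonicity, (\ref{f:ygrowth}) gives $y_-\to\infty$, and then (\ref{f:Kdecay}) gives $K\to0$. The continuity argument at the start of the proof of Lemma \ref{l:hyperbolic} now shows that, in centered coordinates, $h\to\Id$ uniformly on compact subsets of $W$. Thus $y_E\leq2y_-$ at \emph{all} large times. Now (\ref{f:ygrowth}) gives $y_-^2\geq ct$, and (\ref{f:Kdecay}) with $t=(1+c)t_0$ gives $K^2\leq C/t$. Finally $\epsilon\leq Ct^{-1/4}$, so summing (\ref{f:S}) over dyadic intervals gives $y\leq S^2\leq Ct^{1/2}$.
\end{proof}
\end{prop}

\begin{prop}\label{p:equal}
Let $A_t$ be the change to centered coordinates at time $t$. If $\gl>0$, then $A_t^*\gw_t=\gw_*+O(t^{-1/2})$ in $C^\infty_{\mathrm{loc}}(W)$, and $\gl(t)\asymp t^{-1/2}$ for $t\geq1$. If $\gl=0$, then $A_t$ converges to a limit $A$, and $A^*\gw_t\to\gw_*$ exponentially.
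\begin{proof}
Let $\varepsilon(t)$ be $t^{-1/2}$ if $\gl>0$ and $e^{-ct}$ if $\gl=0$. In both cases $y_E\leq Cy_-$, so Lemma \ref{l:hyperbolic} (2) and Proposition \ref{p:finite} apply uniformly in time. In particular the centered coordinates at times $t-2$ and $t$ differ by a bounded linear map with bounded inverse. So in the latter coordinates all derivatives are locally bounded on $[t-1,t]$.

Differentiating (\ref{f:system}) shows that the first spatial derivatives of $h$ solve a linear homogeneous parabolic system, with principal part $\Box$ and coefficients bounded in every $C^k$. These derivatives are $O(\varepsilon)$ by Proposition \ref{p:rates}. By interior estimates, all derivatives of $h$ of positive order are $O(\varepsilon)$, including $\del_th$. The same holds for $\til h$. So at time $t$, in $C^\infty_{\mathrm{loc}}(W)$,
\begin{align*}
h=\Id+O(\varepsilon),\qquad\til h=h_0+O(\varepsilon),\qquad g=\frac{|dz|^2}{a^2h_0(z,z)}+O(\varepsilon),
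\end{align*}
where $h_0$ is a bounded constant matrix of determinant one. Since $g$ is pluriclosed,
\begin{align*}
(\del_1\del_{\bar1}+\del_2\del_{\bar2})\,\frac1{h_0(z,z)}=O(\varepsilon).
\end{align*}
At a unit eigenvector of $h_0$ with eigenvalue $s$, the left side equals $(s-s^{-1})/s^2$. Hence $h_0=\Id+O(\varepsilon)$ and $g=g_*+O(\varepsilon)$.

If $\gl>0$, then $\gl(t)=\gl/y_E(t)\asymp t^{-1/2}$. If $\gl=0$, then $A_t$ and $A_t^{-1}$ are bounded and $\del_th=O(e^{-ct})$, so $A_t$ converges exponentially.
\end{proof}
\end{prop}

\section{Main proofs}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:main}]
First let $M=M_\gl$ be primary, with the scaling of Proposition \ref{p:pair}. Global existence is Proposition \ref{p:finite}. Statements (1)--(3) follow from Propositions \ref{p:distinct} and \ref{p:equal}. When $\ga=\gb$ and $\gl=0$, the factor $e^{-abt/2}$ in (1) may be inserted because dilations act on $M_0$ as isometries of $\gw_*$. By (\ref{f:PCF1}) and $b_2=0$, the area $\int_E\gw_t$ is constant. The maps $A_t$ preserve $\{z_2=0\}$, so this area equals $\int_E\gw_*=4\pi/a$. Thus our scaling is the one in the statement.

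To obtain Cheeger-Gromov convergence, set
\begin{align*}
\Psi_t(z)=\big(z_1+\gl(t)\tau_*(z)z_2^m,\ z_2\big).
\end{align*}
Then $\Psi_t\circ\gamma_0=\gamma_{\gl(t)}\circ\Psi_t$, and $\Psi_t\to\Id$ in $C^\infty_{\mathrm{loc}}(W)$. For large $t$, the map $A_t\Psi_t$ therefore induces a local diffeomorphism $\Phi_t:M_0\to M_\gl$. It is an isomorphism on fundamental groups, hence a diffeomorphism. By construction $\Phi_t^*(g_t,J)$ converges smoothly to $(g_*,J_0)$, where $J_0$ is the complex structure of $M_0$.

To see that $\gw_*$ is a soliton, apply (1) to any suitably scaled pluriclosed metric on $M_0$; one exists by \cite{Gauduchon}. As $t\to\infty$, the solutions $s\mapsto A_t^*\gw_{t+s}$ converge to $(e^{abs/2})^*\gw_*$. So this family solves pluriclosed flow, and $\gw_*$ is a steady soliton.

Now let $M=M_\gl/G$ for a finite group $G$ acting freely. The flow on $M_\gl$ from the lifted metric is $G$-invariant by uniqueness, so the flow on $M$ is global. After scaling, we have diffeomorphisms $\Phi_t$ as above, continuous in $t$. They pull back the action of $G$ to actions $\varrho_t$ on $M_0$ which preserve $\Phi_t^*(g_t,J)$. These structures converge smoothly, so the $\varrho_t$ are precompact in $C^\infty$. Their limit points form a connected set of homomorphisms from $G$ to the compact Lie group $\mathcal K$ of holomorphic isometries of $(M_0,\gw_*)$. Nearby homomorphisms from a finite group to $\mathcal K$ are conjugate, so all limit points are conjugate to a single $\varrho_\infty$. After composing $\Phi_t$ with elements of $\mathcal K$, we may assume $\varrho_t\to\varrho_\infty$. The center of mass construction of Grove and Karcher \cite{GK} then conjugates $\varrho_t$ to $\varrho_\infty$ by diffeomorphisms converging smoothly to the identity. Hence $\varrho_\infty$ is free, and $(M,g_t,J)$ converges to the steady soliton $(M_0,\gw_*)/\varrho_\infty(G)$.
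\end{proof}

\begin{rmk}\label{r:classification}
Suppose $\gw_0$ is a steady soliton on $M_\gl$, scaled as in Theorem \ref{t:main}. Then $\gw_t=\psi_t^*\gw_0$ for biholomorphisms $\psi_t$. The maps $\psi_t\circ\Phi_t$ subconverge to a holomorphic isometry from $(M_0,\gw_*)$ to $(M_\gl,\gw_0)$. A surface of class $0$ contains only one curve, while $M_0$ contains at least two, so $\gl=0$. This recovers the primary case of the theorems of \cite{ZZ}.
\end{rmk}

\begin{proof}[Proof of Corollary \ref{c:main}]
That (3) implies (2) follows from Theorem \ref{t:main} and (\cite{St26} Theorem 1.3). That (2) implies (1) follows from the existence of pluriclosed metrics \cite{Gauduchon}.

Assume (1), and let $(g_\infty,J_\infty)$ be the limit. The lowest eigenvalue of $-4\Delta+R-\frac1{12}|H|^2$ is nondecreasing along the flow, and is constant only on steady solitons \cite{OSW,ST13}. It converges along $t_j$, and hence as $t\to\infty$. By continuous dependence on initial data, it is constant along the flow starting from $g_\infty$ for a short time. So $g_\infty$ is a steady soliton. By (\cite{St19} Theorem 1.1), the limit surface is Calabi-Yau or Hopf. In the first case $b_1(M)$ is even, so $M$ is K\"ahler \cite{BHPV}, and $c_1(M)=0$ because nearby almost complex structures are homotopic. In the second case $b_2(M)=0$ and $\pi_1(M)$ contains $\mathbb Z$ with finite index, so $M$ is a Hopf surface by (\cite{Kod3} Theorem 41).
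\end{proof}

\end{document}
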